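\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\s}{\mathfrak s}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\HFinf}{HF^\infty}
\newcommand{\uHF}{\underline{HF}^\infty}
\newcommand{\uCF}{\underline{CF}^\infty}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\x}{\mathbf x}

\title[Triple cup products and higher differentials]
{Triple cup products and higher differentials in Heegaard Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
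In \cite{OS2}, Ozsv\'ath and Szab\'o calculated $\HFinf(Y,\s)$ for three-manifolds with $b_1(Y)\leq 2$. They later conjectured that, for larger Betti numbers, the spectral sequence calculating this group has no differentials beyond $d_3$. We give a closed formula for the chain complex, valid for all $Y$ and $\s$, and use it to disprove the conjecture at every prime $p$. Indeed, modulo $p$, the differential $d_r$ is non-zero for some three-manifold if and only if $r=3+2j(p-1)$ with $j\geq 0$. Over $\Z$, every odd $r\geq 3$ occurs. We also give an application to Euler characteristics and Turaev's torsion.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed, connected, oriented three-manifold, and write $H=H^1(Y;\Z)$ and $b=b_1(Y)$. Theorem~10.1 of \cite{OS2} calculates $\HFinf(Y,\s)$ under the hypothesis $b\leq 2$. For arbitrary $b$, Theorem~10.12 of that paper calculates the totally twisted group: if $\s$ is torsion, there is a unique class of orientation systems for which
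\begin{equation}\label{eq:Twisted}
\uHF(Y,\s)\cong\Z[U,U^{-1}],\quad\text{with trivial action of $H$.}
\end{equation}
We always use this class for torsion $\s$. For any commutative ring $R$, there is then a universal coefficients spectral sequence
\begin{equation}\label{eq:SS}
E_2=\Lambda^*H\otimes R[U,U^{-1}]\ \Longrightarrow\ \HFinf(Y,\s;R).
\end{equation}
Ozsv\'ath and Szab\'o conjectured that $d_3$ is contraction with the triple cup product, and that all later differentials vanish \cite[Conjecture~4.10]{OS4}. The homology of this contraction is Mark's \emph{cup homology} $HC^\infty(Y;R)$ \cite{Mark}. Our aim is to remove the hypothesis on $b$, and to determine exactly which differentials can occur in \eqref{eq:SS}.

Fix a basis $h_1,\dots,h_b$ of $H$, and let $\Lambda$ be the exterior algebra on the dual basis $\theta_1,\dots,\theta_b$. The triple cup product is a three-form $\mu_Y\in\Lambda^3$. Duality identifies $\Lambda^{b-i}$ with $\Lambda^iH$, and multiplication by $\mu_Y$ with contraction. For a three-form $\omega=\sum_{i<j<l}\omega_{ijl}\theta_i\theta_j\theta_l$, with $\omega_{ijl}$ extended skew-symmetrically, define
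$$
P_{2k+1}(\omega)=\sum_{|I|=2k+1}\operatorname{Pf}\Big(\sum_{l\in I}\omega_{lij}\Big)_{i,j\in I-\{\min I\}}\,\theta_I,
\qquad P(\omega)=\sum_{k\geq 1}P_{2k+1}(\omega).
$$
Here $I\subset\{1,\dots,b\}$, and $\theta_I$ is the product of the $\theta_i$, $i\in I$, in increasing order. Note that $P_3(\omega)=\omega$.

After some algebra in Section~\ref{sec:Algebra}, we prove the following in Section~\ref{sec:Floer}.

\begin{theorem}\label{thm:Formula}
There is a universal sign $\epsilon=\pm1$ with the following property. Let $\s$ be any $\SpinC$ structure on $Y$, and write $2n_i=\langle c_1(\s)\cup h_i,[Y]\rangle$. For a suitable orientation system, $\uCF(Y,\s)$ is chain homotopy equivalent over $\Z[H][U,U^{-1}]$ to $\Lambda\otimes\Z[H][U,U^{-1}]$, with differential given by multiplication by
\begin{equation}\label{eq:Formula}
\sum_{i=1}^b\big(1-U^{-n_i}e^{h_i}\big)\theta_i+\sum_{k\geq 1}U^{-k}P_{2k+1}(\epsilon\mu_Y).
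\end{equation}
The equivalence respects relative gradings, where $\theta_i$ has degree $-1$.
\end{theorem}

Setting $e^{h_i}=1$ gives $\HFinf(Y,\s)$. When $b\leq 2$ the second sum is empty, and we recover the groups calculated in \cite{OS2}. The predicted formula for $d_3$ also follows, up to sign. The second half of the conjecture, however, is false. Our main result, proved in Sections~\ref{sec:Vanishing} and~\ref{sec:Examples}, describes its failure.

\begin{theorem}\label{thm:Main}
Let $p$ be a prime, let $R$ be $\F_p$ or $\Z_{(p)}$, and let $r\geq 2$. There is a three-manifold for which $d_r\neq 0$ in \eqref{eq:SS} if and only if
$$r=3+2j(p-1)\quad\text{for some integer } j\geq 0.$$
For $j\geq 1$, there is such a manifold with $b_1=(j+1)(4p-1)$. In particular, over $\Z$, the differentials which can be non-zero are exactly the $d_r$ with $r\geq 3$ odd.
\end{theorem}

Thus there is no page at which the spectral sequence always collapses, in any positive characteristic. The failure is visible in the groups themselves:

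\begin{cor}\label{cor:Cup}
For each prime $p$ there is a three-manifold $Y$ with $b_1(Y)=8p-2$ such that, for each torsion $\s$,
$$\rk \HFinf(Y,\s;\F_p)<\rk HC^\infty(Y;\F_p),$$
where ranks are taken over $\F_p[U,U^{-1}]$. Hence $\HFinf(Y,\s;\Z)$ and $HC^\infty(Y;\Z)$ are not isomorphic as $\Z[U,U^{-1}]$-modules. On the other hand, the two ranks agree whenever $b_1(Y)\leq 2p$.
\end{cor}

For $p=2$ the example has $b_1=14$, and the two ranks are $5120$ and $5184$. We do not know the least Betti number at which the ranks can differ modulo $p$; by the corollary it lies between $2p+1$ and $8p-2$.

\subsection{An application: Euler characteristics}

For non-torsion $\s$ and $b\geq 1$, the Euler characteristic of $HF^+(Y,\s)$ is, up to sign, Turaev's torsion $\tau(Y,\s)$ \cite[Theorem~1.2]{OS2}. The companion results for $HF^-$ and for torsion $\s$ (Corollary~10.16 and Theorem~10.17 there) assume $b\leq 2$. In Section~\ref{sec:Euler} we remove this restriction.

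\begin{theorem}\label{thm:Euler}
Suppose that $b\geq 2$.
\begin{enumerate}
\item If $\s$ is not torsion, then $HF^-(Y,\s)$ is a finitely generated group, and $\chi(HF^-(Y,\s))=\pm\tau(Y,\s)$.
\item If $\s$ is torsion, grade the groups by integers so that $\uHF(Y,\s)$ lies in even degrees. Then for any field $\F$ and all large $n$,
$$\chi\big(HF^+_{\leq n}(Y,\s;\F)\big)=\pm\tau(Y,\s)+(-1)^n\big(2^{b-2}-\rho_n\big),$$
where $\rho_n$ is the rank over $\F$ of multiplication by $P(\epsilon\mu_Y)$ on the sum of the $\Lambda^i$ with $i\equiv b+n+1 \pmod 2$.
\end{enumerate}
\end{theorem}

\subsection{Relationship with earlier work}

Kronheimer and Mrowka showed that the monopole analogue of \eqref{eq:SS} collapses at $E_4$ in characteristic zero \cite[Chapter~35]{KM}. Their group is identified with $\HFinf$ in \cite{KLT}. Lidman showed by surgery arguments that, for torsion $\s$, $\HFinf$ depends only on the cohomology ring \cite{Lid2}. Jabuka and Mark treated $\Sigma_g\times S^1$ \cite{JM}, where the exponential of a two-form, which is central below, already appears.

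The closest work is that of Lin and Miller Eismeier \cite{LM}. They calculate the monopole groups over $\Z$, including local coefficients and non-torsion $\SpinC$ structures, in terms of certain ``insertion powers'' of $\mu_Y$. Theorem~\ref{thm:Formula} is a counterpart of their calculation, and our logarithmic form plays the role of their rational characteristic classes. What we add at that stage is a closed formula and a chain-level proof within Heegaard Floer theory, which identifies the spectral sequence \eqref{eq:SS} itself. The Pfaffians are those of the Pfaffian-tree theorem of Masbaum and Vaintrob \cite{MV}.

Lin and Miller Eismeier asked whether their groups always agree with cup homology, having found agreement in computer experiments with $b_1\leq 12$. This is Conjecture~2 of Faulkner Valiente and Miller Eismeier \cite{FM}, who prove it for $\Sigma_g\times S^1$ and show that no such isomorphism can be natural over $\F_2$. Corollary~\ref{cor:Cup} disproves that conjecture.

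The case $p=2$ of Corollary~\ref{cor:Cup} contradicts Theorem~1.1 of the preprint \cite{Lid1}, which asserts that $\HFinf$ and cup homology always agree over $\F_2$. We have not located the step at which that argument fails. Because of this conflict, Subsection~\ref{subsec:Smallest} contains a second, short verification of our smallest example, which can be based on \cite{LM} in place of Theorem~\ref{thm:Formula}. The published results of \cite{Lid2} are consistent with ours.

\section{Twisting forms}\label{sec:Algebra}

In this section, complexes are $\Z/2\Z$-graded. We classify complexes with homology as in \eqref{eq:Twisted} by a single odd form.

\subsection{The twisting form}

\begin{defn}
A \emph{line} over an integral domain $R$ is a complex $(C,d)$ of $R$-modules whose homology is one copy of $R$, in even degree, together with commuting even chain maps $t=(t_1,\dots,t_b)$ which induce zero on homology.
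\end{defn}

Write $\Lambda_R=\Lambda\otimes R$. For an odd element $x\in\Lambda_R^{\geq 3}$, the operator
$$D_x=d+\sum_i\theta_it_i-x$$
on $\Lambda_R\otimes C$ has square zero; here $d$ anticommutes with the $\theta_i$. We write $\phi_n$ for the component of an element $\phi$ in $\Lambda^n_R\otimes C$.

\begin{lemma}\label{lemma:Form}
For each line there is a unique $x$ such that $D_x$ has an even cycle $\phi$ with $[\phi_0]\neq 0$ in $H_*(C)$. The cycle can be chosen so that $[\phi_0]$ is a generator.
\end{lemma}

\begin{proof}
Let $\phi_0$ represent a generator. Suppose that $x$ and $\phi$ have been chosen in degrees less than $n$, so that $D_x\phi$ vanishes in those degrees. Since $D_x^2=0$, the degree $n$ component $o_n$ of $D_x\phi$ is a $d$-cycle, and it is odd. If $n$ is even, it is therefore a boundary. If $n$ is odd, then $[o_n]=x_n[\phi_0]$ for some $x_n\in\Lambda_R^n$, and $x_1=0$ because the $t_i$ vanish on homology. In either case we can choose $\phi_n$ to continue the induction.

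For any other $x'$ we have
\begin{equation}\label{eq:Compare}
D_{x'}(\lambda\phi)=(x-x')\lambda\phi\qquad(\lambda\in\Lambda_R).
\end{equation}
Thus $\lambda\mapsto\lambda\phi$ is a chain map from $(\Lambda_R,x-x')$ to $(\Lambda_R\otimes C,D_{x'})$. Filtering by exterior degree shows that it is a quasi-isomorphism. If $D_{x'}$ has a cycle $\phi'$ with $[\phi'_0]\neq 0$, it follows that $(x-x')\lambda=0$ for some $\lambda$ with non-zero constant term. The lowest order term of this equation gives $x=x'$.
\end{proof}

We call $x=x(C,t)$ the \emph{twisting form}. By uniqueness, it is preserved by any even chain map of lines which commutes with the $t_i$ and is non-zero on homology, even if the second line is defined over a larger domain. It is also unchanged by a linear change of the $t_i$, accompanied by the dual change of the $\theta_i$.

Let $G$ be a lattice with basis $h_1,\dots,h_b$. Let $S$ be either $R[G]$, with $t_i=e^{h_i}-1$, or $R[[t_1,\dots,t_b]]$, where $R$ is a principal ideal domain. Suppose that the line $C$ is a complex of free $S$-modules, and let $R'$ be an $R$-algebra. The universal coefficients spectral sequence of $C$ over $R'$ is obtained by filtering $F_*\otimes_SC\otimes_RR'$ by degree in a free $S$-resolution $F_*$ of $R$. From $E_2$ on, it is independent of $F_*$.

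\begin{lemma}\label{lemma:Model}
Let $x=x(C,t)$.
\begin{enumerate}
\item This spectral sequence is that of the complex $(\Lambda_{R'},x)$, filtered by exterior degree.
\item If $S=\Z[G]$, then $C$ is chain homotopy equivalent over $S$ to $(\Lambda\otimes S,\ x-\sum\theta_it_i)$, graded so that $\Lambda^b\otimes S$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $F_*$ to be the Koszul resolution. Then $F_*\otimes_SC=(\Lambda_R\otimes C,D_0)$. By \eqref{eq:Compare}, $\lambda\mapsto\lambda\phi$ is a filtered chain map to it from $(\Lambda_R,x)$. It induces an isomorphism on $E_1$, and continues to do so over $R'$ because $C$ is flat over $R$. This proves (1).

For (2), give $\Lambda\otimes C\otimes_\Z S$ the differential $d+\sum\theta_i(t_i\otimes 1-1\otimes t_i)$, and let $S$ act on the last factor. As before, $\lambda\otimes m\mapsto\lambda\phi\otimes m$ is a quasi-isomorphism to it from $(\Lambda\otimes S,\ x-\sum\theta_it_i)$. The Koszul complex of the elements $t_i\otimes1-1\otimes t_i$ resolves $S$ over $S\otimes S$. Hence projection to $\Lambda^b$, followed by multiplication, is a quasi-isomorphism onto $C$. The cone of the composite is an acyclic complex of free $S$-modules. Since $S$ has finite global dimension, its modules of cycles are projective, so it is contractible.
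\end{proof}

\subsection{Changing coordinates}

\begin{lemma}\label{lemma:Change}
Let $K$ be a field, and let $(C,s)$ be a line over $K$ which is a complex of $K[[s_1,\dots,s_b]]$-modules. Let $B\subset\{1,\dots,b\}$. For $i\in B$, let $t_i=f_i(s)$ be a power series in the $s_l$, $l\in B$, equal to $s_i$ to first order. For $i\notin B$, let $t_i=s_i$. Suppose that
$$x(C,s)=c+\sum_{i\in B}\theta_ia_i,$$
where $c$ and the $a_i$ involve no $\theta_l$ with $l\in B$. Then
$$x(C,t)=c+\sum_{i\in B}\theta_if_i(a).$$
\end{lemma}

\begin{proof}
The $a_i$ are even and nilpotent. We can therefore write
$$f_i(s)-f_i(a)=\sum_{l\in B}m_{il}(s_l-a_l),$$
where the $m_{il}\in K[[s]]\otimes\Lambda$ are even and involve no $\theta_l$ with $l\in B$. Consider the $K[[s]]$-algebra map sending $\theta_l$ to $\sum_i\theta_im_{il}$ for $l\in B$, and fixing the other generators. It carries $\sum_B\theta_l(s_l-a_l)$ to $\sum_B\theta_i(t_i-f_i(a))$. The induced map of $\Lambda_K\otimes C$ commutes with $d$ and fixes $\phi_0$. So it carries the cycle $\phi$ for the first form to a cycle for the second.
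\end{proof}

\subsection{The logarithmic form}

A \emph{$G$-line} is a complex $C$ of $\Z[G]$-modules whose homology is $\Z$, in even degree and with trivial action. Let $\Q[[s]]$ be the completed symmetric algebra of $G\otimes\Q$, where $s_i$ is the element corresponding to $h_i$. The map $e^{h_i}\mapsto\exp(s_i)$ identifies it with the completion of $\Q[G]$ at the augmentation ideal, so it is flat over $\Z[G]$. We define
$$L(C)=x\big(\Q[[s]]\otimes_{\Z[G]}C,\ s\big)\in\Lambda^*\operatorname{Hom}(G,\Q).$$
This is independent of the basis.

\begin{lemma}\label{lemma:Log}
\begin{enumerate}
\item If there is an even equivariant chain map between $G$-lines $C$ and $C'$ which is non-zero on homology, then $L(C)=L(C')$.
\item If $C$ is viewed as a $G'$-line by a homomorphism $\rho\colon G'\to G$, its logarithmic form is $\rho^*L(C)$.
\item If $L(C)$ is a three-form $\omega$, then the twisting form of $C$ with respect to $t_i=e^{h_i}-1$ is $P(\omega)$.
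\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from uniqueness. For (2), the map $\rho^*$ on exterior algebras carries $\sum\theta_is_i$ to $\sum\theta_l'\rho(s_l')$. Applying it to $\phi$ shows that $\rho^*L(C)$ is the twisting form of $\Q[[s]]\otimes C$ with respect to the $\rho(s'_l)$. The natural map to this line from $\Q[[s']]\otimes_{\Z[G']}C$ is a quasi-isomorphism, and (2) follows.

For (3), write an odd form as $y=c+\theta_ia$, with $c$ and $a$ free of $\theta_i$, and put
$$\Phi_i(y)=c+\theta_i(e^a-1).$$
By Lemma~\ref{lemma:Change}, applied to one variable at a time, the twisting form is $\Phi_1\cdots\Phi_b(\omega)$. Its coefficient at $\theta_I$ can be found after setting the other variables to zero. So it suffices to find its top coefficient, denoted $\langle\,\cdot\,\rangle$, when $b\geq 3$ is odd.

Let $\partial_i=\partial/\partial\theta_i$ and $\Delta_m=\partial_1+\dots+\partial_m$. If $m\geq 2$ and $y=c+\theta_ma$, then
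$$\Delta_my=a+\Delta_{m-1}c-\theta_m\Delta_{m-1}a,\qquad
\Delta_{m-1}\Phi_my=\Delta_{m-1}c-\theta_me^a\Delta_{m-1}a.$$
The exponentials of these two forms have the same part divisible by $\theta_m$, namely $-\theta_me^{a+\Delta_{m-1}c}\Delta_{m-1}a$. Therefore
$$\langle\theta_1e^{\Delta_b\omega}\rangle=\langle\theta_1e^{\Delta_{b-1}\Phi_b\omega}\rangle=\dots=\langle\theta_1e^{\partial_1\Phi_2\cdots\Phi_b\omega}\rangle=\langle\Phi_1\cdots\Phi_b\omega\rangle.$$
Since $\Delta_b\omega=\sum_{i<j}\big(\sum_l\omega_{lij}\big)\theta_i\theta_j$, the left side is the required Pfaffian.
\end{proof}

\section{Calculation of $\uCF$}\label{sec:Floer}

We now prove Theorem~\ref{thm:Formula}. We first remove the dependence on the $\SpinC$ structure, and then calculate the logarithmic form by a bordism argument.

\subsection{Moving the basepoint}

For $h\in H$, write $2n_\s(h)=\langle c_1(\s)\cup h,[Y]\rangle$. The following is the change of basepoint familiar from knot Floer homology; compare \cite[Remark~10.13]{OS2}.

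\begin{lemma}\label{lemma:Basepoint}
Let $h\in H$ act on $\uCF(Y,\s)$ by $U^{-n_\s(h)}e^h$. For any two $\SpinC$ structures $\s$ and $\s'$, there are diagrams and orientation systems for which the resulting relatively graded complexes of $\Z[H][U,U^{-1}]$-modules are isomorphic.
\end{lemma}

\begin{proof}
We use Sections 2, 4 and 5 of \cite{OS1}. Choose a diagram of genus at least three with two basepoints $z$ and $w$, representing a knot dual to $\s'-\s$, so that $\s_w(\x)-\s_z(\x)=\s'-\s$ for each intersection point $\x$. By finger moves and winding along curves which miss both basepoints, arrange that $\s=\s_z(\x_0)$ for some $\x_0$, and that the diagram is strongly $\s$-admissible for $z$.

Let $\Pi=\pi_2(\x_0,\x_0)$. A class $\varphi\in\Pi$ determines an element $h\in H_2(Y)\cong H$, independently of the basepoint, and its Maslov index is $2n_\s(h)+2n_z(\varphi)$. Strong admissibility says precisely that each non-zero class of index zero has a positive multiplicity somewhere. This condition does not mention the basepoint, so the diagram is also strongly $\s'$-admissible for $w$.

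After choosing a complete set of paths from $\x_0$, we record each holomorphic disk by its class in $\Pi$. This gives a complex over $\Z[\Pi]$, in which $U$ is the class of the Heegaard surface. The splittings $\Pi\cong H\oplus\Z$ given by $n_z$ and $n_w$ identify it with $\uCF(Y,\s)$ and $\uCF(Y,\s')$ respectively. The index zero class over $h$ acts as $U^{-n_\s(h)}e^h$ in the first description, and as $U^{-n_{\s'}(h)}e^h$ in the second.
\end{proof}

Suppose now that $\s$ is torsion. Setting $U=1$ identifies $\Z$-graded complexes over $\Z[H][U,U^{-1}]$ with $\Z/2\Z$-graded complexes over $\Z[H]$. By \eqref{eq:Twisted}, it turns $\uCF(Y,\s)$ into an $H$-line $C(Y)$. Put $L(Y)=L(C(Y))$. The invariance proofs in \cite[Section~8]{OS2} provide equivariant quasi-isomorphisms between the complexes of different diagrams. So Lemmas~\ref{lemma:Log} and~\ref{lemma:Basepoint} show that $L(Y)$ depends on neither the diagram nor $\s$.

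\subsection{Bordism invariance}

We use the following result of Behrens and Golla \cite[Section~4.1]{BG}, which is the twisted version of a calculation in \cite[Section~9]{OS3}.

\begin{prop}\label{prop:Handle}
Let $W$ be the cobordism from $Y$ to $Y'$ obtained by attaching a two-handle along a rationally null-homologous knot, and suppose that $b_2^+(W)=0$. For a $\SpinC$ structure on $W$ whose restrictions $\s$ and $\s'$ to the ends are torsion, the induced map $\uHF(Y,\s)\to\uHF(Y',\s')$ is an isomorphism.
\end{prop}

We need only that the map is non-zero for one such $\SpinC$ structure. These structures exist: extend a torsion structure from $Y'$ over $W$, and note that every class in $H_2(Y;\Q)$ is represented in the knot exterior, which lies in $Y'$.

The map is induced by a chain map counting holomorphic triangles \cite[Section~8.2]{OS2}. This chain map commutes with $U$ and with $H^1(W)$, which acts on both complexes by restriction. (If the orientation system induced on $Y'$ differs from the standard one by a character, that character is trivial on $H^1(W)$, because the map is equivariant and non-zero.) By Lemma~\ref{lemma:Log},
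\begin{equation}\label{eq:Handle}
L(Y)\text{ and }L(Y')\text{ have the same pull-back to }H^1(W).
\end{equation}

In fact, \eqref{eq:Handle} holds for every cobordism consisting of one two-handle. The knot exterior has just one rationally null-homologous slope, so the attaching knot or its dual is rationally null-homologous. If only one of them is, we read the cobordism starting from that end, and the intersection form vanishes. If both are, then $W$ is definite, and either $W$ or $-W$, viewed as a cobordism from $Y'$ to $Y$, is negative definite.

\begin{lemma}\label{lemma:Bordism}
Let $\iota_i\colon G\to H^1(Y_i)$, for $i=0,1$, be split injections with $\iota_0^*\mu_{Y_0}=\iota_1^*\mu_{Y_1}$. Then $\iota_0^*L(Y_0)=\iota_1^*L(Y_1)$.
\end{lemma}

\begin{proof}
Let $T$ be the torus with $H^1(T)=G$. The $\iota_i$ are induced by maps $Y_i\to T$ which are surjective on fundamental groups. By hypothesis, these maps represent the same class in $H_3(T)=\Omega_3(T)$. So they extend over a connected oriented cobordism $W$, which we build without zero- or four-handles.

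Given a one-handle, close up its core by a path in $Y_0$, chosen so that the resulting circle is null-homotopic in $T$. Surgery on this circle replaces the one-handle by a two-handle, and the map to $T$ extends over the new cobordism. Treat the three-handles in the same way, starting from $Y_1$. Now apply \eqref{eq:Handle} to each two-handle in turn, and pull back to $G$.
\end{proof}

\begin{prop}\label{prop:Log}
There is a sign $\epsilon$ such that $L(Y)=\epsilon\mu_Y$ for all $Y$.
\end{prop}

\begin{proof}
For degree reasons, $L(T^3)=\epsilon\mu_{T^3}$ for some $\epsilon\in\Q$. By Lemmas~\ref{lemma:Log}(3) and~\ref{lemma:Model}, $\epsilon$ is an integer, and $\HFinf(T^3)$ is calculated by $\Lambda^*\Z^3$ with differential $\epsilon\mu_{T^3}$. This group is free of rank six over $\Z[U,U^{-1}]$ (see \cite{OS3} and \cite[Section~10.3]{OS2}), so $\epsilon=\pm1$.

Next let $Z=\#^NT^3$, so that $\mu_Z=v_1+\dots+v_N$, where $v_i$ is the volume form of the $i$-th summand. By Lemma~\ref{lemma:Bordism}, $L(Z)$ is fixed by all automorphisms of $H^1(Z)$ which fix $\mu_Z$. Invariance under $SL_3(\Z)^N$ shows that it is a combination of products of the $v_i$. Interchanging two summands changes the sign of any product containing both of their volume forms. So $L(Z)$ is a linear combination of the $v_i$. Applying Lemma~\ref{lemma:Bordism} to the inclusion of each summand gives $L(Z)=\epsilon\mu_Z$.

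Finally, for any $Y$ there is a split injection $H\to H^1(Z)$, for some $N$, which pulls $\mu_Z$ back to $\mu_Y$. Indeed, for each monomial $m\,\theta_i\theta_j\theta_l$ of $\mu_Y$ we map $H$ to one copy of $\Z^3$ by $(m\theta_i,\theta_j,\theta_l)$, and for each $i$ we map it to a further copy by $(\theta_i,0,0)$. Lemma~\ref{lemma:Bordism} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Formula}]
By Proposition~\ref{prop:Log} and Lemma~\ref{lemma:Log}(3), the twisting form of $C(Y)$ is $P(\epsilon\mu_Y)$. Lemma~\ref{lemma:Model}(2) now gives the theorem for torsion $\s$, the powers of $U$ being determined by the grading. Lemma~\ref{lemma:Basepoint} gives the general case.
\end{proof}

\section{Differentials which vanish}\label{sec:Vanishing}

The formula \eqref{eq:Formula} uses the coordinates $e^{h_i}-1$ on the group ring. Once a prime $p$ is fixed, better coordinates are available.

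Let $\cO$ be the ring of integers of a finite unramified extension $K$ of $\Q_p$, with residue field $\F_q$. Let $\cO[[H]]\subset K[[s]]$ be the completion of $\cO[H]$ at the augmentation ideal, and let $\mathfrak m$ be its augmentation ideal. A \emph{coordinate system} is a list $t_1,\dots,t_b\in\mathfrak m$ giving a basis of $\mathfrak m/\mathfrak m^2=H\otimes\cO$. Then $\cO[[H]]=\cO[[t]]$, and we take the $\theta_i$ to be the dual basis.

\begin{lemma}\label{lemma:Coordinates}
For any coordinate system $t$, the form $x=x(K[[s]]\otimes C(Y),t)$ has coefficients in $\cO$. For $R=\cO$ or $\F_q$, the spectral sequence \eqref{eq:SS}, with $U=1$, is that of $(\Lambda_R,x)$.
\end{lemma}

\begin{proof}
The ring $\cO[[H]]$ is flat over $\Z[H]$, so $\cO[[H]]\otimes C(Y)$ is a line over $\cO$, and by uniqueness its twisting form is $x$. Extension of scalars carries a free resolution of $\Z$ to one of $\cO$, and induces an isomorphism of the spectral sequences over $R$ from $E_1$ on. Now apply Lemma~\ref{lemma:Model}(1).
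\end{proof}

The extensions $\Z_{(p)}\subset\cO$ and $\F_p\subset\F_q$ are faithfully flat, so they do not affect whether a differential vanishes.

\begin{prop}\label{prop:Vanishing}
Over $\Z_{(p)}$ or $\F_p$, we have $d_r=0$ unless $r=3+2j(p-1)$ for some $j\geq 0$.
\end{prop}

\begin{proof}
Take $\cO=\Z_p$, and let $f(s)=\sum s^n/n!$, summed over $n\geq 1$ with $n\equiv 1\pmod{p-1}$. For $p=2$ this is $e^s-1$. For odd $p$,
$$f(s)=\frac1{p-1}\sum_{\zeta^{p-1}=1}\zeta^{-1}e^{\zeta s}.$$
This lies in $\Z_p[[e^s-1]]$, since $\zeta\in\Z_p$ and $e^{\zeta s}=\sum_n\binom{\zeta}{n}(e^s-1)^n$. Thus $t_i=f(s_i)$ is a coordinate system.

By Proposition~\ref{prop:Log} and Lemma~\ref{lemma:Change}, the form $x$ is obtained from $\epsilon\mu_Y$ by successive substitutions $c+\theta_ia\mapsto c+\theta_if(a)$. If all components of $a$ have degree congruent to $2$ modulo $2p-2$, then so do all components of $f(a)$. Hence all components of $x$ have degree congruent to $3$. The complex $(\Lambda_R,x)$ is therefore graded modulo $2p-2$, with differential of degree $3$. Since $d_r$ raises exterior degree by $r$, the result follows.
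\end{proof}

\section{Differentials which do not vanish}\label{sec:Examples}

Fix a prime $p$ and an integer $j\geq 1$, and put
$$q=p^{j+1},\qquad \delta=j(p-1).$$
We construct a three-manifold with $d_{2\delta+3}\neq 0$. Its triple cup product is modeled on that of $\Sigma_{2p-1}\times S^1$, with $\Z$ replaced by an order in a number field. Over $\cO$ this form splits into $j+1$ independent pieces. The higher differentials arise because Frobenius couples each piece to the next.

\subsection{The three-manifolds}

Let $A=\Z[X]/(F)$, where $F$ is monic of degree $j+1$ and irreducible modulo $p$. Then $\cO=A\otimes\Z_p$ is unramified over $\Z_p$, with residue field $\F_q$; let $\sigma$ be its Frobenius automorphism. Put $A^*=\operatorname{Hom}(A,\Z)$ and
$$G=A^*\oplus(A\oplus A)^{2p-1}.$$
This lattice has rank $(j+1)(4p-1)$. Let $y_m,z_m\colon G\to A$, for $1\leq m\leq 2p-1$, be the projections. For $u\in A^*$, let $a(u)$ be the integral two-form obtained by applying $u$ to $\sum_my_m\wedge z_m$. Choose a basis $u_0,\dots,u_j$ of $A^*$, with dual basis $\vartheta_0,\dots,\vartheta_j$, and put
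$$\omega=\sum_{l=0}^j\vartheta_l\,a(u_l).$$
Every integral three-form is the triple cup product of a three-manifold \cite{Sullivan}. Choose $Y$ with $H=G$ and $\epsilon\mu_Y=\omega$.

The trace form identifies $A^*\otimes\Z_p$ with $\cO$, and the maps $\sigma^0,\dots,\sigma^j$ identify $A\otimes\cO$ with $\cO^{j+1}$. Writing $y_{m,i}=\sigma^iy_m$ and $z_{m,i}=\sigma^iz_m$, we have
$$a(u)=\sum_{i=0}^j\sigma^i(u)\,a_i,\qquad\text{where}\quad a_i=\sum_{m}y_{m,i}z_{m,i}.$$
Let $\cE_i$ be the exterior algebra over $\cO$ on the $y_{m,i}$ and $z_{m,i}$, and let $\cE=\cE_0\otimes\dots\otimes\cE_j$. The divided powers $\gamma_k(a_i)=a_i^k/k!$ lie in $\cE_i$.

\begin{lemma}\label{lemma:Koszul}
There is a coordinate system in which the twisting form of $Y$ is
$$x=\sum_{l=0}^j\vartheta_l\big(e^{a(u_l)}-1\big).$$
\end{lemma}

\begin{proof}
Consider the summand $A$ of $G$ corresponding to $y_m$. Let $s_0,\dots,s_j$ be the basis of $A\otimes\cO$ dual to the $y_{m,i}$. Modulo the ideal $(s_0^2,\dots,s_j^2)$ of $K[[s_0,\dots,s_j]]$, we have
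$$e^v\equiv\prod_i\big(1+\sigma^i(v)s_i\big)\qquad(v\in A).$$
So $\cO[[A]]$ maps to $\cO[s_0,\dots,s_j]/(s_0^2,\dots,s_j^2)$. This map is an isomorphism on augmentation ideals modulo their squares, and hence it is onto. Lifting the $s_i$, we obtain coordinates $t_i=f_i(s)$ with $f_i(s)\equiv s_i$ modulo $(s_0^2,\dots,s_j^2)$.

Now $\omega=c+\sum_iy_{m,i}\alpha_i$, where $c$ is free of the $y_{m,i}$ and $\alpha_i=z_{m,i}\sum_l\sigma^i(u_l)\vartheta_l$. Since $\alpha_i^2=0$, we have $f_i(\alpha)=\alpha_i$. By Lemma~\ref{lemma:Change}, passing from these $s_i$ to the $t_i$ leaves the twisting form equal to $\omega$. Do the same for all the summands corresponding to the $y_m$ and $z_m$. Finally, use the coordinates $e^{u_l}-1$ on $A^*$, and apply Lemma~\ref{lemma:Change} once more.
\end{proof}

\subsection{Detecting a differential}

Introduce a variable $\hbar$. For $u\in\cO$, put
$$T(u)=\hbar^{-1}\big(e^{\hbar a(u)}-1\big)\in\cE[\hbar],$$
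and let $J$ be the ideal generated by $T(u_0),\dots,T(u_j)$.

\begin{lemma}\label{lemma:Criterion}
Suppose that $w\in\cE$ is homogeneous and $\hbar^\delta w\in J$. Suppose also that there is an $\cO[\hbar]$-linear map
$$\psi\colon\cE[\hbar]/J\longrightarrow\F_q[\hbar]/(\hbar^\delta)$$
with $\psi(w)=1$. Then $d_{2\delta+3}\neq 0$, both over $\cO$ and over $\F_q$.
\end{lemma}

\begin{proof}
Give $\hbar$ degree $-2$, so that $T(u)$ has degree $2$. Let $n$ be the degree of $w$, and put $\Theta=\vartheta_0\cdots\vartheta_j$. Write $\hbar^\delta w=\sum T(u_l)v_l$, with $v_l$ homogeneous of degree $n-2\delta-2$. Setting $\hbar=1$, we find that
$$x\cdot\sum_l\frac{\partial\Theta}{\partial\vartheta_l}\,v_l(1)=\Theta w,\qquad v_l(1)\in\cE^{\geq n-2\delta-2}.$$
So the class of $\Theta w$ in $E_{2\delta+3}$ lies in the image of $d_{2\delta+3}$.

Suppose that this class vanishes, over either ring. Then $\Theta w$ is the leading term of $x\xi$, for some $\xi$ whose components have degree at least $\deg(\Theta w)-2\delta-2$. Keep only the terms of $\xi$ which contain exactly $j$ of the $\vartheta_l$ and have the appropriate parity. This gives
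$$\sum_l\big(e^{a(u_l)}-1\big)v'_l\equiv w\pmod{\cE^{>n}},\qquad v'_l\in\cE^{\geq n-2\delta},$$
possibly with coefficients in $\F_q$. Use $\hbar$ to make the $v'_l$ homogeneous of degree $n-2\delta$. Then $\sum T(u_l)v_l'\equiv\hbar^{\delta-1}w$ modulo $\hbar^\delta$. Applying $\psi$ gives $\hbar^{\delta-1}=0$, a contradiction.
\end{proof}

To find $w$ and $\psi$, we pass to a summand of $\cE$ suggested by Steinberg's tensor product theorem for $SL_2$. In what follows, a summand of $\cE_i$ means a graded direct summand for the action of all the $\gamma_k(a_i)$.

The exterior algebra on a pair $y,z$ is the sum of $V=\langle 1,yz\rangle$ and two rank one pieces $\langle y\rangle$ and $\langle z\rangle$, which are killed by $yz$. Hence $V^{\otimes g}$ is a summand of $\cE_i$ for each $g\leq 2p-1$. Since $(p-1)!$ is a unit, the symmetric tensors form a summand $\St$ of $V^{\otimes(p-1)}$, with basis $1,a_i,\dots,a_i^{p-1}$. We choose summands $M_i\subset\cE_i$ as follows:
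$$M_0=\St\otimes V^{\otimes p},\qquad M_i=\St\otimes V^{\otimes(p-1)}\ \ (0<i<j),\qquad M_j=V^{\otimes 0}.$$
Put $M=M_0\otimes\dots\otimes M_j$.

Grade $M_i$ by the number of factors $yz$, which we call the \emph{level}. It runs from $0$ to $g_i$, where $g_0=2p-1$, $g_j=0$, and $g_i=2p-2$ otherwise. The lowest and highest levels have rank one, and $\gamma_{g_i}(a_i)$ maps the first onto the second. A product of elements of levels $k_0,\dots,k_j$ is given level $\sum k_i$ and \emph{weight} $\sum k_ip^i$. We give $\hbar$ level $-1$ and weight $0$.

Let $\mathbf 1$ generate the weight zero part of $M$. The element $\mathbf t=\prod_i\gamma_{g_i}(a_i)\mathbf 1$ generates the part of highest weight. It has weight $2p^j-1$ and level $2\delta+1$.

Define operators $\Gamma_N$ on $M[\hbar]$ by the following identity in an indeterminate $\lambda$:
\begin{equation}\label{eq:Gamma}
\prod_{i=0}^j\exp\big(\hbar\lambda^{p^i}a_i\big)=\sum_{N\geq 0}\lambda^N\Gamma_N.
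\end{equation}
Thus $\Gamma_N$ preserves level and raises weight by $N$. For $N\geq 1$, put $c_N=\hbar^{-1}\Gamma_N$.

\begin{lemma}\label{lemma:Quotient}
The module $M[\hbar]/\sum_{N\geq 1}c_NM[\hbar]$ is a direct summand of $\cE[\hbar]/J$.
\end{lemma}

\begin{proof}
The module $M$ has a complement in $\cE$ which is preserved by all the $\gamma_k(a_i)$. So it suffices to show that $\sum_lT(u_l)M[\hbar]=\sum_Nc_NM[\hbar]$.

If $u=\sum n_\alpha v_\alpha$ with $n_\alpha\in\Z_p$, then $1+\hbar T(u)=\prod(1+\hbar T(v_\alpha))^{n_\alpha}$. By the binomial theorem, $T(u)$ is a polynomial over $\Z_p[\hbar]$ in the $T(v_\alpha)$, without constant term. We may therefore replace the $u_l$ by any set which spans $\cO$ over $\Z_p$.

Take the roots $\lambda$ of $\lambda^{q-1}=1$, for which $\sigma^i(\lambda)=\lambda^{p^i}$. Since the highest weight $2p^j-1$ is at most $q-1$, we have $c_N=0$ for $N\geq q$, and $T(\lambda)=\sum_{N=1}^{q-1}\lambda^Nc_N$ on $M[\hbar]$. Conversely, $c_N=(q-1)^{-1}\sum_\lambda\lambda^{-N}T(\lambda)$ for $1\leq N\leq q-1$.
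\end{proof}

Let $Q$ be the weight $p^j$ part of $M[\hbar]/\sum_{0<N<p^j}c_NM[\hbar]$. By Lemma~\ref{lemma:Quotient}, the quotient of $Q$ by the single element $c_{p^j}\mathbf 1$ is a direct summand of $\cE[\hbar]/J$. Below, a bar denotes reduction modulo $p$.

\begin{lemma}\label{lemma:Cyclic}
The $\cO[\hbar]$-module $Q$ is generated by an element $w\in M$ of level $\delta+1$ and weight $p^j$, with $\prod_{i<j}\gamma_{p-1}(a_i)\bar w=\bar{\mathbf t}$.
\end{lemma}

\begin{proof}
Modulo $\hbar$, the operator $c_N$ is $a_i$ if $N=p^i$, and is zero otherwise. So $Q/(p,\hbar)$ is the weight $p^j$ part of
$$\bigotimes_{i<j}\bar M_i/a_i\bar M_i.$$
The ring $\F_q[a]/(a^p)$ is a Hopf algebra with $a$ primitive, and $\overline{\St}$ is a free module over it. Hence so is $\bar M_i$ for $i<j$, being the tensor product of $\overline{\St}$ with another module. It follows that $\gamma_{p-1}(a_i)$ maps $\bar M_i/a_i\bar M_i$ isomorphically onto the kernel of $a_i$. The highest level of $\bar M_i/a_i\bar M_i$ is therefore $g_i-(p-1)$, and it is one-dimensional.

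Consequently, the highest weight of the tensor product is
$$p+(p-1)(p+\dots+p^{j-1})=p^j.$$
This weight space is one-dimensional, and has level $p+(j-1)(p-1)=\delta+1$. Choose a homogeneous lift $w$ of a generator, scaled to satisfy the stated equation. It generates $Q$ by Nakayama's lemma, applied first to the grading by level and then to the local ring $\cO$.
\end{proof}

\begin{prop}\label{prop:NonVanishing}
For the manifold $Y$, we have $d_{2\delta+3}\neq 0$ over $\cO$ and over $\F_q$.
\end{prop}

\begin{proof}
In characteristic $p$, the maps $\lambda\mapsto\lambda^{p^i}$ are additive. So the left side of \eqref{eq:Gamma} takes sums to products, and on $\bar M[\hbar]$ we have
$$\Gamma_N\Gamma_{N'}=\binom{N+N'}{N}\Gamma_{N+N'}.$$
Among the expressions $p^j-1=\sum k_ip^i$, the base $p$ expansion is the only one which minimizes $\sum k_i$, and the minimum is $\delta$. Thus
$$\nu=\hbar^{-\delta}\Gamma_{p^j-1}$$
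is a polynomial in $\hbar$, with constant term $\prod_{i<j}\gamma_{p-1}(a_i)$.

By Lucas' theorem, $\binom{p^j-1+N}{N}$ is congruent to $0$ modulo $p$ for $0<N<p^j$, and to $1$ for $N=p^j$. The first congruence gives $\nu c_N=0$ for $0<N<p^j$. So $\nu$ induces a map $Q\to\F_q[\hbar]\cdot\bar{\mathbf t}$. The second gives
$$\nu c_{p^j}\bar{\mathbf 1}=\hbar^{-\delta-1}\Gamma_{2p^j-1}\bar{\mathbf 1}=\hbar^{\delta}\,\bar{\mathbf t}.$$
Moreover, $\nu\bar w$ has level $2\delta+1$, so it is a constant multiple of $\bar{\mathbf t}$. By Lemma~\ref{lemma:Cyclic}, $\nu\bar w=\bar{\mathbf t}$.

The element $c_{p^j}\mathbf 1$ has level one. Since $w$ generates $Q$, we have $c_{p^j}\mathbf 1=\kappa\hbar^\delta w$ in $Q$ for some $\kappa\in\cO$. Applying $\nu$ shows that $\kappa\equiv 1\pmod p$, so $\kappa$ is a unit. Hence $\hbar^\delta w\in J$. Finally, $\nu$ descends to a map from $Q/(c_{p^j}\mathbf 1)$ to $\F_q[\hbar]/(\hbar^\delta)$ which sends $w$ to $1$. Extend it by zero to $\cE[\hbar]/J$, and apply Lemma~\ref{lemma:Criterion}.
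\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
The condition on $r$ is necessary by Proposition~\ref{prop:Vanishing}. The case $j=0$ is realized by $T^3$, and the cases $j\geq 1$ by Proposition~\ref{prop:NonVanishing}. Over $\Z$, the even differentials vanish because the twisting form is odd. Taking $p=2$ shows that every odd $r\geq 3$ occurs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Cup}]
By Lemma~\ref{lemma:Model}(1), the page $E_4$ is cup homology. In the example with $j=1$, the non-zero differential $d_{2p+1}$ lowers the rank over $\F_p$. The statement over $\Z$ follows from the universal coefficients theorem. If $b\leq 2p$, there is no room for a differential $d_r$ with $r\geq 2p+1$, and Proposition~\ref{prop:Vanishing} excludes those with $3<r<2p+1$.
\end{proof}

\subsection{The smallest example}\label{subsec:Smallest}

Take $p=2$, $j=1$ and $F=X^2-X-1$. With respect to integral coordinates $\vartheta_0$, $\vartheta_1$ and $\alpha_m,\alpha'_m,\beta_m,\beta'_m$ on $G\cong\Z^{14}$, the form is
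$$\omega=\sum_{m=1}^3\Big(\vartheta_0\big(\alpha_m\beta_m+\alpha'_m\beta'_m\big)+\vartheta_1\big(\alpha_m\beta'_m+\alpha'_m\beta_m+\alpha'_m\beta'_m\big)\Big).$$
We check directly that $d_5\neq 0$, working over $\F_4$. By the proof of Lemma~\ref{lemma:Log},
$$P_5(\omega)=\sum_v v\,\gamma_2(\partial\omega/\partial v),$$
summed over the fourteen coordinates $v$. The terms with $v\neq\vartheta_0,\vartheta_1$ are divisible by $\vartheta_0\vartheta_1$.

We have $a(u_l)=u_la_0+u_l^2a_1$. Choose $k_0,k_1\in\F_4$ with $\sum k_lu_l=1$ and $\sum k_lu_l^2=0$. Since $u_l^4=u_l$, we get
$$\sum k_la(u_l)=a_0,\qquad\sum k_l\gamma_2(a(u_l))\equiv\gamma_2(a_1)\pmod{a_0a_1}.$$
Put $\eta=y_{1,0}y_{2,0}y_{3,0}$, which is killed by $a_0$, and put $\xi=(k_0\vartheta_1+k_1\vartheta_0)\eta$. Then
$$\omega\xi=0,\qquad P_5(\omega)\xi=\vartheta_0\vartheta_1\,\eta\,\gamma_2(a_1).$$
It remains to see that $\eta\gamma_2(a_1)$ is non-zero in $\bar\cE_0/(a_0)\otimes\bar\cE_1/(a_1)$. Clearly $\eta\notin(a_0)$. Also $\gamma_2(a_1)$ is a sum of three monomials, and the sum of the coefficients of these three monomials vanishes on $(a_1)$. So $\gamma_2(a_1)\notin(a_1)$, and $d_5[\xi]\neq 0$.

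Modulo two, $P_5(\omega)$ is the insertion square displayed in the introduction of \cite{LM}. Hence this paragraph, together with \cite[Theorem~A]{LM} and \cite{KLT}, gives a second proof of the inequality in Corollary~\ref{cor:Cup} for $p=2$.

The ranks can also be found by hand. Both groups are the homology of a Koszul complex on two elements of $\bar\cE$. By duality, the outer two homology groups of such a complex have the same dimension, and its Euler characteristic is zero. So the total rank is four times the dimension of the quotient of $\bar\cE$ by the two elements. We have
$$\bar\cE_i=N_i\oplus\F_4^{\,8},\qquad N_i=\bar V^{\otimes 3}\oplus 6\,\bar V^{\otimes 2}\oplus 12\,\bar V,\qquad\dim N_i=56.$$
For cup homology, $a_i$ acts freely on $N_i$, and the quotient has dimension $(28+8)^2=1296$.

For $\HFinf$, we take coinvariants of the additive group $\F_4$, acting by $e^{a(u)}$. The tensor product of a copy of $\bar V$ from $\bar\cE_0$ and one from $\bar\cE_1$ is the regular representation, so $N_0\otimes N_1$ is free. The coinvariants of $\bar V^{\otimes3}$, $\bar V^{\otimes 2}$ and $\bar V$ have dimensions $3$, $2$ and $1$, so those of $N_i$ have dimension $27$. The quotient therefore has dimension $56^2/4+2\cdot 8\cdot 27+64=1280$. This gives the ranks $5184$ and $5120$.

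\section{Euler characteristics}\label{sec:Euler}

We use a result of Ai and Ni \cite[Proposition~3.2]{AN}. Suppose that $\s$ is torsion, and let $\mathbb L$ be the Novikov field, made into a $\Z[H]$-algebra by a non-zero class in $H^2(Y;\mathbb R)$. Then $HF^+(Y,\s;\mathbb L)$ is finite dimensional, and its Euler characteristic is $\pm\tau(Y,\s)$.

\begin{proof}[Proof of Theorem~\ref{thm:Euler}]
For (1), choose the basis so that $n_1>0$ and $n_i=0$ for $i>1$. Set $e^{h_i}=1$ in \eqref{eq:Formula}, and filter by exterior degree. The homology of the linear term is
$$\Z[U]/(U^{n_1}-1)\otimes\Lambda^*(\theta_2,\dots,\theta_b).$$
This is finitely generated, and has Euler characteristic zero because $b\geq 2$. Hence the same is true of $\HFinf(Y,\s)$. The result follows from \cite[Theorem~1.2]{OS2} and the long exact sequence relating $HF^-$, $\HFinf$ and $HF^+$.

For (2), let $\mathbb K$ be any field which is a $\Z[H]$-algebra. Then
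$$\chi\big(HF^+_{\leq n}(Y,\s;\mathbb K)\big)=\chi\big(CF^+_{\leq n}\big)-(-1)^n\rk_{\mathbb K}\partial_{n+1},$$
and the first term on the right does not depend on $\mathbb K$. For large $n$, the map $\partial_{n+1}$ is a differential of $\uCF(Y,\s)$.

Homotopy equivalent complexes of finitely generated free $\Z[H]$-modules become isomorphic after adding contractible ones. The differentials of a contractible complex have the same rank over every $\mathbb K$. So the difference between the ranks of $\partial_{n+1}$ over $\mathbb L$ and over $\F$ can be calculated in the complex \eqref{eq:Formula}.

Over $\F$, with trivial action of $H$, the rank in that complex is $\rho_n$. Over $\mathbb L$, the linear term of \eqref{eq:Formula} is non-zero, so each of the two halves of the differential has rank at least $2^{b-2}$. Their ranks add up to at most $2^{b-1}$, so both equal $2^{b-2}$. Therefore
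$$\chi\big(HF^+_{\leq n}(Y,\s;\F)\big)-\chi\big(HF^+_{\leq n}(Y,\s;\mathbb L)\big)=(-1)^n\big(2^{b-2}-\rho_n\big),$$
and the result of Ai and Ni completes the proof.
\end{proof}

\end{document}
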